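# The string hypothesis for quantum affine algebras and zeros of solutions of $T$-systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the string hypothesis, at finite length $L$ and for every $0<q<1$, for periodic spin chains of arbitrary untwisted affine type. Consider a string content with a $1$-string of each colour and with vacancy numbers at least $C\log L$. We realize it by as many orthogonal eigenvectors as Kuniba and Nakanishi predicted, and we show that the Bethe–Takahashi equations hold with an error exponentially small in the vacancy numbers. In weight spaces of regular macroscopic weight, these eigenvectors account for all but a vanishing proportion of the dimension. The main tool is an estimate, uniform in $L$, which comes from the $T$-system of Kirillov–Reshetikhin modules.

## 1. Introduction

Let $U_q(\hat{\mathfrak g})$ be an untwisted quantum affine algebra with $0<q<1$, and let $W=V^{\otimes L}$ be a tensor power of a fundamental representation. A joint eigenvalue of the transfer matrices on $W$ is encoded by finitely many complex numbers, its Bethe roots. This paper addresses the following question: do the Bethe roots really fall into strings, and are there as many string states as the fermionic formulas predict?

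A string is a set $\{zq_i^{k-1},zq_i^{k-3},\dots,zq_i^{1-k}\}$ with $|z|=1$. The hypothesis that the roots are close to a union of strings comes from Bethe [2]. It underlies the thermodynamics of Takahashi [22] and Gaudin [9]. By counting strings formally, Kirillov and Reshetikhin [14] arrived at their multiplicity formulas. Kuniba and Nakanishi [17] found the analogous number $R(N)$ for trigonometric chains, where $N$ is the string content.

The resulting character identities are now theorems, by work of Nakajima [20], Hernandez [10] and Di Francesco–Kedem [4]. Their proofs do not produce solutions of the Bethe equations. Moreover the hypothesis is false if taken literally: it fails for some two-magnon states [5, 11] and near the antiferromagnetic ground state [1].

There are positive results in three directions. Kozlowski [16] treats classes of real roots for $sl_2$. Kuniba and Nakanishi [17] construct generic string solutions in all types as germs at $q=0$, with $L$ fixed. The recent preprint [24] studies the hypothesis for the XXZ chain, and also counts zeros of fused transfer matrices. We treat an arbitrary $\mathfrak g$ at a fixed value of $q$, uniformly in $L$ (Theorems 3.1 and 3.2). The proof has two main points.

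*First point: an estimate which improves itself.* We attach to each type of string a rational function $a_{i,k}$. Suppose that all these functions are smaller than a fixed constant on certain circles. Then the $q$-characters of Kirillov–Reshetikhin modules are dominated there by a single monomial. As their values have no poles, we deduce that $-\log|a_{i,k}|$ is a Green potential up to a bounded error, so that $a_{i,k}$ is in fact exponentially small. Reading spectral information from the zeros of solutions of functional relations is an idea of the physics literature [15, 18]. Here the location of the zeros is proved.

*Second point: deformation in $q$.* For small $q$ we construct $R(N)$ solutions by the method of [17], and we show that they are eigenvalues. The transfer matrices are normal, so these eigenvalues continue analytically in $q$. By the first point the strings survive along the way.

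*Complementary result: completeness.* We compare $R(N)$ with the terms of the Kirillov–Reshetikhin formula. The $Q$-system then shows that our eigenvectors almost fill the weight spaces of regular macroscopic weight.

We do not treat $q=1$, nor completeness at weights of size $o(L)$. In type $G_2$ the module $V$ must be the $7$-dimensional one. In the other types it is any fundamental module.

Section 2 contains background and Section 3 the statements. The estimate is proved in Section 4. In Section 5 we show that solutions of the Bethe equations are eigenvalues. Theorem 3.1 is proved in Section 6 and Theorem 3.2 in Section 7.

## 2. Background

### 2.1. Notation

Let $(C_{ij})_{i,j\in I}$ be the Cartan matrix of the simple Lie algebra $\mathfrak g$, with simple roots $\alpha_i$ and fundamental weights $\Lambda_i$. Let $r_i$ be the coprime positive integers such that $B_{ij}=r_iC_{ij}=(\alpha_i,\alpha_j)$ is symmetric, and put $q_i=q^{r_i}$.

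The *level* of $z\in\mathbb C^*$ is defined by $|z|=q^{\operatorname{lev}z}$. We write
$$F^{[s]}(z)=F(zq^s),\qquad F^*(z)=\overline{F(1/\bar z)},\qquad b_m(z)=\frac{q^m-z}{1-q^mz}.$$
Then $b_m^*=b_{-m}=1/b_m$ and $b_m(z)b_m(1/z)=1$. For $m\ne0$ we have $b_m(1)=-1$.

When a node $i$ is fixed, we put $r=r_i$ and $F^{\langle k\rangle}=\prod_{s=1}^kF^{[(k+1-2s)r]}$. For example $b_r^{\langle k\rangle}=b_{kr}$.

We fix a sufficiently small $\varepsilon_0>0$, depending only on $\mathfrak g$.

### 2.2. Transfer matrices and Bethe roots

Let $W$ be a tensor product of fundamental modules, of highest weight $\Lambda$. Let $\Omega_i$ be the multiset of spectral parameters of the factors attached to $i$.

Fix a *twist* $\zeta$ in the maximal torus. For a finite dimensional module $V'$, the transfer matrix $t_{V'}(z)$ is the trace over $V'(z)$ of $\zeta\mathcal R$, where $\mathcal R$ is the universal $R$-matrix. It is a power series in $z$. Its coefficients commute, preserve the weight spaces of $W$, and are polynomial in the $1/w$, $w\in\Omega_i$.

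Let $\lambda=\Lambda-\sum m_i\alpha_i$, and let $X=(X_i)$ be multisets in $\mathbb C^*$ with $|X_i|=m_i$. Put
$$Q_i(z)=\prod_{x\in X_i}(1-z/x),\qquad Y_i(z)=\zeta^{\Lambda_i}\prod_{x\in X_i}b_{r_i}(z/x),$$
$$a_i(z)=\zeta^{-\alpha_i}\prod_{w\in\Omega_i}b_{r_i}(z/w)\prod_{j\in I}\prod_{x\in X_j}b_{B_{ij}}(z/x)^{-1}.$$
The *Bethe equations* are $a_i(x)=-1$ for $x\in X_i$, with denominators cleared.

There are unique series $f_i(z)$ with $f_i(0)=q^{-(\Lambda,\Lambda_i)}$, depending only on $W$, such that the substitution
$$Y_{i,c}\mapsto f_i(cz)Y_i(cz)\tag{1}$$
in $q$-characters sends the root monomial $A_{i,c}^{-1}$ to $a_i(cz)$. We say that $X$ *gives an eigenvalue* if $W_\lambda$ contains a nonzero vector on which each $t_{V'}(z)$ acts by the image of $\chi_q(V')$.

Below, "generic" means algebraically independent over the field generated by the other data.

**Theorem 2.1** ([7], [6]). *Suppose that $W$ is simple and $\zeta$ is generic. Every joint eigenvalue on $W_\lambda$ is given by a solution $X$ of the Bethe equations. In the limit of infinite twist, these solutions tend to the parameters of the monomials $A_{i,c}^{-1}$ in the $\ell$-weights of $W_\lambda$.*

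Except in Section 5, we take $W=V^{\otimes L}$, where $V$ is the fundamental module of a node $i_0$, and we normalize $z$ so that all $w$ equal $1$. We suppose that $\zeta$ lies in the compact torus. In type $G_2$ we suppose that $r_{i_0}=1$.

### 2.3. The $T$-system

Put $H_{i,k}=Y_i^{\langle k\rangle}$ and $a_{i,k}=a_i^{\langle k\rangle}$. Apply (1) to the $q$-character of the Kirillov–Reshetikhin module $W^{(i)}_{k,q_i^{1-k}}$ and divide by $f_i^{\langle k\rangle}$. The result is a rational function
$$T_{i,k}=H_{i,k}\,\Phi_{i,k}^{[r]},$$
where $\Phi_{i,k}$ is a universal polynomial in the $a_j^{[s]}$ with constant term $1$. For $k=0$ all these functions are $1$. We omit the index $i$ when it is fixed.

We have $a_k=G_k/(H_{k+1}H_{k-1})$, where
$$G_k=b_{kr}^{\,L\delta_{i,i_0}}\prod_{(j,l,e)}H_{j,l}^{[e]}.$$
The product runs over at most three triples, which describe the factors of the module $S^{(i)}_{k}$ of [10, §3.3]. In each triple, $j$ is adjacent to $i$ and $|e|\le r_j-1$. Let $S_k$ be the same expression with $T_{j,l}$ in place of $H_{j,l}$. The $T$-system [10, Theorem 3.4] reads
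$$T_k^{[r]}T_k^{[-r]}=T_{k+1}T_{k-1}+S_k.\tag{2}$$

**Lemma 2.2.** *As formal power series in the variables $a_j^{[s]}$,*
$$\Phi_k=\prod_{u=0}^{k-1}\prod_{v\ge0}\Bigl(1+\psi_{k-u+v}^{[(u+v)r]}\Bigr),\quad\text{where}\quad\psi_k=\frac{S_k}{T_{k+1}T_{k-1}}=a_k\,\frac{\prod\Phi_{j,l}^{[e+r_j]}}{\Phi_{k+1}^{[r]}\Phi_{k-1}^{[r]}}.\tag{3}$$
*These equations determine the $\Phi_{i,k}$. Every monomial of $\Phi_{i,k}$ is a product of functions $a_{j,l}^{[s]}$ with $s\geq0$.*

*Proof.* Put $Z_k=\Phi_k/\Phi_{k-1}^{[r]}$. Equation (2) says that $Z_k=(1+\psi_k)Z_{k+1}^{[r]}$. By [10, Lemma 5.8], $Z_k-1$ is divisible by $a_k$, so $Z_k\to1$ formally. This gives (3). The other assertions follow by iterating (3). ∎

### 2.4. Complementary results

**Lemma 2.3.** *The coefficients of the transfer matrices are normal operators for a positive definite Hermitian form on $W$. For fixed $\zeta$, their joint eigenvalues are given by real analytic functions of $q\in(0,1)$.*

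*Proof.* In its global basis [12], $V$ depends analytically on $q$. It carries a Hermitian form for which each Chevalley generator $e_i$, including $e_0$, is adjoint to a positive multiple of $k_if_i$. By almost orthonormality of the basis [21], this form is positive definite for small $q$. It is nondegenerate for all $q\in(0,1)$ because $V$ is simple, so it stays positive definite.

The adjunction $\dagger$ respects the coproduct, and $\mathcal R^{\dagger\otimes\dagger}=\mathcal R_{21}$. On the tensor product of a simple module with $V$, the operators $\mathcal R_{21}$ and $\mathcal R^{-1}$ are scalar multiples of one rational function of the spectral parameter. Moreover $\mathcal R^{-1}$ is obtained from $\mathcal R$ by applying the antipode to the first factor. Since $\zeta^\dagger=\zeta^{-1}$, the adjoint of a transfer matrix is thus proportional to the transfer matrix of another simple module.

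So the commutative algebra of transfer matrices is stable under $\dagger$. The last assertion is Rellich's theorem [13, II.6]. ∎

**Lemma 2.4.** *Suppose that $q^{(\lambda,\alpha_i)}\le\varepsilon_0$ for all $i$. Each joint eigenvalue on $W_\lambda$ comes, by (1), from unique power series $f_iY_i$ with constant terms $\zeta^{\Lambda_i}q^{-(\lambda,\Lambda_i)}$. Their coefficients depend analytically on $q$ and on the eigenvalue. In particular an eigenvalue is given by at most one $X$.*

*Proof.* It suffices to consider fundamental modules $V'$, and the constant terms agree. By [8], the $i$-th fundamental $q$-character is $Y_{i,1}$ times a polynomial with constant term $1$ in the $A_{j,c}^{-1}$. It involves only variables $Y_{j,q^s}$ with $s\ge0$.

Let $y_{j,n}$ be the coefficient of $z^n$ in $\log (f_jY_j)$. We have $|a_j(0)|\le\varepsilon_0$. So the coefficient of $z^n$ in the logarithm of the $i$-th eigenvalue is $y_{i,n}+\sum_jO(\varepsilon_0)y_{j,n}$, plus a polynomial in earlier coefficients. This system is invertible. ∎

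## 3. The string hypothesis

### 3.1. Strings and the Bethe–Takahashi equations

A *type* is a pair $a=(i,k)$ with $i\in I$ and $k\geq1$. A *content* is a finitely supported family $N=(N_a)$ of nonnegative integers. For $b=(j,l)$ put
$$\Gamma_{ab}=\frac{B_{ij}}{r_ir_j}\min(kr_i,lr_j),\qquad P_a=L\delta_{i,i_0}-\sum_b\Gamma_{ab}N_b,\qquad\sigma_a=P_a+N_a.$$
The matrix $\Gamma$ is positive semidefinite, and the $P_a$ are the *vacancy numbers*. The weight of $N$ is $\lambda=L\Lambda_{i_0}-\sum kN_{i,k}\alpha_i$, and $P_{i,k}=\langle\lambda,\alpha_i^\vee\rangle$ for large $k$.

The Kirillov–Reshetikhin and Kuniba–Nakanishi numbers are
$$M(N)=\prod_a\binom{\sigma_a}{N_a},\qquad R(N)=\det(P_a\delta_{ab}+\Gamma_{ab}N_b)\prod_a\frac1{\sigma_a}\binom{\sigma_a}{N_a},$$
where $a$ and $b$ run over the types that occur in $N$.

Choose $N_a$ *centres* $z_s$ of each type $a$. Let $X_i^{\rm id}$ be the union of the strings $\{z_sq_i^{k-1},\dots,z_sq_i^{1-k}\}$ for the centres of types $(i,k)$. Denote the associated functions by $Q_i^{\rm id}$ and $a^{\rm id}_{i,k}$. The *Bethe–Takahashi equations* are $a_{i,k}^{\rm id}(z_s)=-1$ for $z_s$ of type $(i,k)$.

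Explicitly, $a^{\rm id}_{i,k}$ is the product of $\zeta^{-k\alpha_i}b_{kr_i}^{L\delta_{i,i_0}}$ and of one factor $\prod_{m>0}b_m(z/z_s)^{n_m}$ for each centre. For a centre of type $b=(j,l)$, the exponents are defined by
$$\sum_{m>0}n_m(q^m-q^{-m})=(q^{-B_{ij}}-q^{B_{ij}})[k]_{q_i}[l]_{q_j}.$$
Expanding the right side gives
$$\sum_mn_m=\delta_{ab}-\Gamma_{ab},\qquad n_m\geq0\ \text{ for }m<r_i.\tag{4}$$

### 3.2. Statements

**Theorem 3.1** (The string hypothesis). *For each $q\in(0,1)$ there are constants $C,c>0$, depending only on $\mathfrak g$ and $q$, with the following property. Let $L\ge2$, and let $N$ be a content of weight $\lambda$ such that*
$$N_{i,1}\ge1\ \text{ for all }i,\qquad p:=\min_aP_a\ge C\log L.$$
*Then $W_\lambda$ contains $R(N)$ mutually orthogonal joint eigenvectors with the following properties. The eigenvalue of each is given by some $X$, and there are $N_a$ distinct centres of each type $a$ on the unit circle such that:*

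1. *$|a^{\rm id}_{i,k}(z_s)+1|\le e^{-cp}$ for every centre $z_s$ of type $(i,k)$.*
2. *$|Q_i(z)/Q_i^{\rm id}(z)-1|\le e^{-cp}$ whenever $\operatorname{dist}(\operatorname{lev}z,\mathbb Z)\ge C/p$.*
3. *Let $K$ be the largest length of a string. If $p^2\ge CKL\log L$, there are bijections $x\mapsto x'$ from $X_i^{\rm id}$ to $X_i$ with $|x'/x-1|\le e^{-cp/K}$.*

*Eigenvectors attached to different contents are orthogonal.*

No genericity is assumed, so the theorem applies to the untwisted chain $\zeta=1$.

**Theorem 3.2** (Completeness). *Let $\lambda_L$ be weights of $V^{\otimes L}$ such that $\lambda_L/L$ tends to a regular dominant point $\bar\lambda$ in the interior of the convex hull of the weights of $V$. Then the eigenvectors of Theorem 3.1 span a subspace of $W_{\lambda_L}$ of dimension $(1-o(1))\dim W_{\lambda_L}$.*

*This remains true if we keep only those for which every Bethe root is within relative distance $e^{-c'\sqrt L}$ of its string position, for some $c'>0$ independent of $L$.*

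In the proofs we denote the given value of $q$ by $q_0$ and let $q$ vary in $(0,q_0]$. In Sections 4 and 6, the constants $C$ and $c$ depend only on $\mathfrak g$ and $q_0$, and may change from line to line.

## 4. The main estimate

Fix $0<\delta\le1/4$ and put $\mathcal G=\{z:\operatorname{dist}(\operatorname{lev}z,\mathbb Z)\ge\delta\}$.

**Definition 4.1.** $X$ is *admissible* if, for all $i$ and $k\ge1$:

- (a) $X_i$ is stable under $x\mapsto1/\bar x$;
- (b) $T_{i,k}$ has no pole of level $>-r_i-1$;
- (c) $|a_{i,k}|\le\varepsilon_0$ on $\mathcal G\cap\{0<\operatorname{lev}<r_i\}$.

Condition (a) implies $H_k^*=1/H_k$, $G_k^*=1/G_k$ and $a_k^*=1/a_k$.

**Theorem 4.2.** *Let $X$ be admissible, and let $\sigma$ be the winding number of $a_{i,k}$ on the circle of level $1/2$. Then*
$$|a_{i,k}(z)|\le C\exp(-c\,\sigma\operatorname{lev}z)\qquad\text{on }\ \mathcal G\cap\{0<\operatorname{lev}<r_i\}.$$
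*The constants do not depend on $L$, $k$ or $\delta$.*

### 4.1. Preliminary results

**Lemma 4.3.** *Let $X$ be admissible. On $\mathcal G$ we have*
$$\Phi_{i,k}=1+O(\varepsilon_0)\ \text{ if }\operatorname{lev}>0,\qquad\Phi_{i,k}=a_{i,k}\,(1+O(\varepsilon_0))\ \text{ if }-1<\operatorname{lev}<0.$$
*Suppose moreover that $|a_{j,l}|\le\varepsilon\le\varepsilon_0$ on $\mathcal G\cap\{1/4\le\operatorname{lev}<r_j\}$ for all $j,l$. Then $\Phi_{i,k}=1+O(\varepsilon)$ on $\mathcal G\cap\{\operatorname{lev}\geq1/4\}$.*

*Proof.* Put $k*m=\{|k-m|+1,|k-m|+3,\dots,k+m-1\}$, a set of $\min(k,m)$ elements. The identity $y^m[k]_y=[k]_y[m+1]_y-y^{-1}[k]_y[m]_y$ gives
$$a_k^{[mr]}=\prod_{l\in k*(m+1)}a_l\ \prod_{l\in k*m}\bigl(a_l^{[-r]}\bigr)^{-1}.\tag{5}$$
Evaluate this at a point of $\mathcal G$ of level $t\in(0,r)$. By (a) and (c), every factor has modulus at most $\varepsilon_0$. So $|a_k|\le\varepsilon_0^{\min(k,m+1)}$ at level $t+mr$. Under the additional hypothesis, and if $t+mr\geq1/4$, one factor $\varepsilon_0$ can be replaced by $\varepsilon$, because $t$ or $r-t$ is at least $1/2$.

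Fix $z\in\mathcal G$ of positive level such that $zq^{\mathbb Z}$ avoids $X$. Regard (3) as a fixed point equation for the family $\bigl(\Phi_{j,l}(zq^s)\bigr)_{j,l,\,s\geq0}$, in the ball of centre $1$ and radius $1/2$ of $\ell^\infty$. On this ball, the sum of the moduli of the terms $\psi$ in (3) is at most
$$C\sum_{u=0}^{k-1}\sum_{v\ge0}\varepsilon_0^{\,v+\min(k-u,\,u+1)}=O(\varepsilon_0).$$
So the equation is a contraction, and its fixed point is $1+O(\varepsilon_0)$. Under the additional hypothesis the same bound is $O(\varepsilon)$.

All this remains true if each $a_j$ is multiplied by $\tau$ with $|\tau|\le1$. The fixed point is holomorphic in $\tau$ and continuous up to $|\tau|=1$. By Lemma 2.2 its Taylor series is the polynomial $\Phi$. So the fixed point is $\Phi$. The estimates extend to the excluded points by continuity.

Finally, (2) can be written
$$\Phi_k\Phi_k^{[2r]}=\Phi_{k+1}^{[r]}\Phi_{k-1}^{[r]}+a_k\prod\Phi_{j,l}^{[e+r_j]}.$$
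All the shifts here are at least $1$, and $|a_k|\ge1/\varepsilon_0$ on $\mathcal G\cap\{-1<\operatorname{lev}<0\}$. This gives the remaining estimate. ∎

**Lemma 4.4.** *An admissible $X$ does not meet $\mathcal G$.*

*Proof.* By (b) and Lemma 4.3, $H_k$ has no pole in $\mathcal G\cap\{\operatorname{lev}>-r\}$. Up to a constant, $H_k=Q_i^{[-kr]}/Q_i^{[kr]}$.

Suppose that $x\in X_i\cap\mathcal G$ has maximal level $t$. By (a), $t>0$. Take $k=\lceil t/r\rceil$. As $xq^{-kr}$ is not a pole of $H_k$, the point $xq^{-2kr}$ belongs to $X_i$. Its level is less than $-t$, which contradicts (a). ∎

### 4.2. Proof of Theorem 4.2

Write $F\approx F'$ if $F/F'=1+O(\varepsilon_0)$ on $\mathcal G$. By Lemma 4.3, $T_{j,l}\approx H_{j,l}$ at levels $>-r_j$. So $T_{j,l}T_{j,l}^*\approx1$ for $|\operatorname{lev}|<r_j$. This product is holomorphic there, and the maximum principle gives
$$T_{j,l}\neq0\quad\text{for }|\operatorname{lev}|\le r_j-\delta.\tag{6}$$
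Similarly, $S_k$ is holomorphic and $S_k\approx G_k$ at levels $>-1$. By reflection, $S_k^*$ is holomorphic and $S_k^*\approx1/G_k$ at levels $<1$.

We use two functions. The first is $\psi=\psi_k$. By (6) it is holomorphic for $-1+\delta\le\operatorname{lev}\le r-\delta$, and $\psi\approx a_k$. The maximum principle shows that $\psi\psi^*=1+O(\varepsilon_0)$ for $|\operatorname{lev}|\le1-\delta$. So $\psi$ has no zero in that annulus, and $|\psi|=1+O(\varepsilon_0)$ at level $0$.

The second function is
$$\tilde\psi=(T_{k+1}T_{k-1}S_k^*)^{[-2r]}.$$
By (b) it is holomorphic for $r-1<\operatorname{lev}<2r+1$. At levels $>r$ we have $\tilde\psi\approx1/a_k^{[-2r]}$. As before, $\tilde\psi$ has no zero for $|\operatorname{lev}-2r|\le1-\delta$, and $|\tilde\psi|=1+O(\varepsilon_0)$ at level $2r$. For $r-1<\operatorname{lev}<r$, the second estimate of Lemma 4.3 applies to $\Phi_{k\pm1}^{[-r]}$ and gives
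$$\tilde\psi\approx\frac{a_{k+1}^{[-r]}a_{k-1}^{[-r]}}{a_k^{[-2r]}}=a_k\approx\psi.$$

So the two functions almost agree where they overlap. We work in the coordinate $\log z/\log q$. Using a cutoff function of the level, glue $-\log|\psi|$ and $-\log|\tilde\psi|$ across $r-5/8\le\operatorname{lev}\le r-3/8$. We obtain a function $U$ on the annulus $0\le\operatorname{lev}\le2r$ such that
$$-\Delta U=2\pi\sum_y\delta_y+O(\varepsilon_0),\qquad U=O(\varepsilon_0)\ \text{ on the boundary}.$$
Here $y$ runs over the zeros of $\psi$ and $\tilde\psi$ in their respective parts of the annulus. Their levels lie in $[3/4,2r-3/4]$. There are $2\sigma$ of them, because the winding numbers at levels $1/2$ and $2r-1/2$ are $\sigma$ and $-\sigma$.

Let $g$ be the Green function of the annulus. Then
$$U(z)=\sum_yg(z,y)+O(\varepsilon_0).\tag{7}$$
The annulus is the quotient of a fixed strip by a translation of length at most $2\pi/|\log q_0|$. Its Green function dominates that of the strip, so $g(z,y)\geq c\operatorname{lev}z$ for $0\le\operatorname{lev}z\le r$. On $\mathcal G\cap\{0<\operatorname{lev}<r\}$ we have $U=-\log|a_k|+O(\varepsilon_0)$, and the theorem follows. ∎

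**Corollary 4.5.** *Suppose that $q=q_0$ and $\sigma\ge C$. For $|\operatorname{lev}z|\le c$, the function $z\psi_k'/\psi_k$ has real part at least $c\sigma$ and modulus at most $C\sigma$.*

*Proof.* Extend $g(\cdot,y)$ across the unit circle by odd reflection. As $\psi\psi^*=1+O(\varepsilon_0)$, formula (7) remains true for $|\operatorname{lev}|\le1/4$, and all its terms are harmonic there. Now differentiate. The normal derivative of each $g(\cdot,y)$ on the unit circle lies between two positive constants, and its second derivatives are bounded nearby. ∎

## 5. Solutions of the Bethe equations are eigenvalues

We call $X$ *off-diagonal* if the elements of each $X_i$ are distinct, and $x\ne q^{B_{ij}}x'$ whenever $x\in X_i$, $x'\in X_j$ and $B_{ij}\neq0$.

**Proposition 5.1.** *Let $\zeta$ be generic and $\lambda$ as in Lemma 2.4. Every off-diagonal solution $X$ of the Bethe equations for $V^{\otimes L}$ gives an eigenvalue.*

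*Proof.* Consider larger chains, with $|\Omega_i|=L_i\geq\max(L,2m_i)$ for all $i$. Put $\mathcal P_i(z)=\prod_{w\in\Omega_i}(1-z/w)$. We allow $1/w=0$, so that $\mathcal P_i$ is any polynomial of degree at most $L_i$ with constant term $1$. Let $\mathcal Z$ be the variety of triples formed by a twist, polynomials $\mathcal P_i$ and an off-diagonal solution.

The equation at a root $x\in X_i$ is a linear relation between $\mathcal P_i(xq_i)$ and $\mathcal P_i(xq_i^{-1})$, with nonzero coefficients. The $2m_i$ points $xq_i^{\pm1}$ are distinct, so these relations are independent. Thus $\mathcal Z$ is an affine bundle over the space of twists and roots. It is irreducible, of dimension $|I|+\sum L_i$.

Take a generic twist and generic $w$. For each $i$, choose $m_i$ of the factors attached to $i$, and consider the $\ell$-weight in which exactly these factors are lowered once. By Theorem 2.1, some eigenvalue is given by a solution whose roots degenerate to points $wq_i^{\pm1}$ with distinct $w$. This solution is off-diagonal. By transcendence degree it is a generic point of $\mathcal Z$.

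Giving an eigenvalue is a closed condition, and for generic $w$ it does not depend on the order of the factors. So it holds at every point of $\mathcal Z$, for every order.

Our solution $X$ defines a point of $\mathcal Z$: take $1/w=0$ for the additional factors, and take the twist $\zeta q^{\Lambda'}$, where $\Lambda'$ is their total highest weight. At this point the transfer matrices are block triangular with respect to the weight $\Lambda'-\beta$ of the additional factors. The diagonal block is the transfer matrix of $V^{\otimes L}$ with twist $\zeta q^\beta$, acting in weight $\lambda+\beta$.

So our eigenvalue occurs in one such block. By Theorem 2.1 it is given there by some $X'$ with $\sum|X_i'|\alpha_i=\sum m_i\alpha_i-\beta$. The series $f_iY_i$ for $X$ and for $X'$ have the same constant terms. The uniqueness in Lemma 2.4 gives $X'=X$, so $\beta=0$. ∎

## 6. Proof of Theorem 3.1

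Fix $N$ as in the theorem. Put $\delta=C_1/p$, where $C_1$ is so large that the bound of Theorem 4.2 is at most $\varepsilon_0/2$ whenever $\sigma\ge p$.

We use the piecewise linear functions
$$p_i(y)=L\delta_{i,i_0}\min(y,r_i)-\sum_{j,l}C_{ji}N_{j,l}\min(y,lr_j),\qquad y\ge0.$$
We have $p_i(kr_i)=r_iP_{i,k}$, and $p_i$ is concave between consecutive multiples of $r_i$. So $p_i(y)>0$ for $y>0$.

### 6.1. The centres at $q=0$

For $m>0$ we have $b_m(z)\to-z$ as $q\to0$. By (4), the Bethe–Takahashi equations become the string centre equations of [17]:
$$(-z_s)^{\sigma_a}\prod_{s'}z_{s'}^{\Gamma_{ab}-\delta_{ab}}=-\zeta^{k\alpha_i}.\tag{8}$$
Here $a=(i,k)$ is the type of $z_s$, and $b$ is the type of $z_{s'}$.

The centres of type $a$ have the form $y_a\xi$, where $\xi$ runs over a set of $N_a$ distinct $\sigma_a$-th roots of unity. There are $\sigma_a$ ways to write them in this form. Once the sets are chosen, the $y_a$ satisfy a monomial system with matrix $F=(P_a\delta_{ab}+\Gamma_{ab}N_b)$, and $\det F>0$.

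So (8) has exactly $R(N)$ solutions with distinct centres in each type, up to order. They lie on the unit circle. They are nondegenerate, since the matrix of exponents of (8) has determinant $\det F\cdot\prod\sigma_a^{N_a-1}$.

**Lemma 6.1.** *For almost every $\zeta$, all these solutions have the following properties. No centre equals $1$. Two centres are distinct if their colours are adjacent, or if they have the same colour and lengths of the same parity.*

*Proof.* Let $\varphi_i=\arg\zeta^{\alpha_i}$. Up to a constant, the argument of a centre of type $a$ is the linear form $v_a(\varphi)$ defined by $(Fv)_{i,k}=k\varphi_i$. It suffices to show that these forms are nonzero, and distinct for the pairs of different types in the statement.

Fix $i$. Define functions $Z_j$ and numbers $v_{j,l}$ recursively, for increasing $y$, by
$$Z_j(y)=\delta_{ij}y+\sum_{j',l}C_{j'j}N_{j',l}\,v_{j',l}\,(y-lr_{j'})_+,\qquad v_{j,l}=\frac{Z_j(lr_j)}{p_j(lr_j)}.$$
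Then $v=v(\varphi)$ for $\varphi_j=Z_j'(\infty)$. By induction, $Z_j\ge0$ if $j$ is at even distance from $i$ in the Dynkin diagram, and $Z_j\le0$ otherwise. Also $Z_i(y)\geq y$. So $v_{i,k}>0\geq v_{j,l}$ for $j$ adjacent to $i$.

Consider the Wronskian $Z_i'p_i-Z_ip_i'$. It is piecewise constant and vanishes near $0$. For $j$ adjacent to $i$, it jumps at $lr_j$ by $|C_{ji}|N_{j,l}(Z_i-v_{j,l}p_i)\ge0$. If $i=i_0$, it also jumps at $r_i$ by $LZ_i$.

We have $N_{j,1}\ge1$ for all $j$, and $r_{i_0}=1$ in type $G_2$. So a positive jump occurs before $3r_i$. Thus $Z_i/p_i$ is nondecreasing, and $v_{i,k}<v_{i,k'}$ whenever $k'\geq k+2$. ∎

Until the end of §6.4, we take $\zeta$ generic over $\mathbb Q$ and as in Lemma 6.1.

### 6.2. Small values of $q$

Let $o_{i,k}(t)$ be the order in $q$ of $a_{i,k}^{\rm id}$ at a general point of level $t$, as $q\to0$. The function $b_m$ contributes $\min(t,m)$ for $t,m\geq0$, and $o_{i,k}$ is odd.

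**Lemma 6.2.** *We have $o_{i,k}(t)>0$ for $t>0$.*

*Proof.* By (5) it suffices to treat $0<t\le r$. By (4), $o_{i,k}$ is concave on $[0,r]$, so it suffices to treat $t=r$. By oddness, $o_{i,k}(r)=o_{i,1}(y)$ with $y=kr$.

A string of type $(i,l)$ contributes $-\min(y-r,lr)-\min(y+r,lr)$ to $o_{i,1}(y)$. A string of adjacent type $(j,l)$ contributes $\sum_e\min(y+e,lr_j)$, where $e$ runs over $|C_{ji}|$ symmetric shifts with $|e|<r$. By concavity of $\min(\cdot,lr_j)$,
$$o_{i,1}(y)\ge\tfrac12\bigl(p_i(y-r)+p_i(y+r)\bigr)>0.\qquad∎$$

**Proposition 6.3.** *For small $q$, each of the $R(N)$ solutions of (8) extends analytically to an admissible $X$ which gives an eigenvalue. These eigenvalues are distinct. The winding number of $a_{i,k}$ at level $1/2$ is $\sigma_{i,k}$.*

*Proof.* For a centre of type $(i,k)$ we look for roots
$$x_1=z_sq_i^{k-1},\qquad x_u=x_{u+1}q_i^2(1+d_u)\quad(1\le u<k).$$
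We replace the Bethe equations by the products of the first $u$ of them, for $1\le u\le k$. In such a product, the factors between $x_1,\dots,x_u$ multiply to $(-1)^u$. The factor between $x_u$ and $x_{u+1}$ has a simple pole at $d_u=0$. By Lemma 6.1, every other factor is a power of $q$ times a holomorphic unit near $q=d=0$.

So for $u<k$ the equation reads
$$d_u=q^{\,o_{i,u}((k-u)r)}\cdot(\text{unit}),$$
and the exponent is positive by Lemma 6.2. For $u=k$ the equation reduces to (8) at $q=d=0$. The implicit function theorem gives a unique solution. For small $q\ne0$ it is off-diagonal and avoids $q^{\mathbb Z}$. By uniqueness it satisfies (a).

For rational $q$, Proposition 5.1 shows that $X$ gives an eigenvalue. By continuity this holds for all small $q>0$. The eigenvalues are distinct by Lemma 2.4.

Now $T_{i,k}$ is an eigenvalue of a transfer matrix built from $R$-matrices normalized on highest weight vectors. These are regular outside $q^{\mathbb Z}$. So a pole of $T_{i,k}$ can only come from the factors $b_{r_{i_0}}^L$. The corresponding factor of $a_{i_0,l}$ has its pole at level $-lr_{i_0}\le-1$. So Lemma 2.2 gives (b).

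For each fixed $k$, condition (c) follows from Lemma 6.2 and the winding number from (4). To handle large $k$, telescope $a_{i,k}$ into a product of factors $b_m(zq^e/x)^{\pm1}$ with $m\geq k-1$ and $|e|\le2$, whose number does not depend on $k$. As $\prod_{x\in X_j}|x|=1$, we get
$$|a_{i,k}(z)|=|z|^{\langle\lambda,\alpha_i^\vee\rangle}\bigl(1+O(q^{k-k_0})\bigr)\qquad(|\operatorname{lev}z|\le3,\ k>k_0).\tag{9}$$
Here $k_0$ and the implied constant may depend on $N$ and $L$. So (c) holds for all $k$ simultaneously when $q$ is small. ∎

### 6.3. Continuation to $q_0$

By Lemma 2.3, the $R(N)$ eigenvalues continue analytically to $(0,q_0]$, with mutually orthogonal eigenvectors. By Lemma 2.4, so do the power series $Q_i$.

Three properties are expressed by the vanishing of real analytic functions of $q$: that $Q_i$ is a polynomial of degree $m_i$ with leading coefficient of modulus one, condition (a), and condition (b). For (b), note that for small $q$ the product of $T_{i,k}$ with a fixed product of factors $1-zq^s$, $s\ge r_i+1$, is a polynomial of bounded degree. These properties therefore hold on all of $(0,q_0]$.

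The set of $q$ for which (c) holds is closed. It is also open. Indeed, suppose that it contains $(0,q_1]$. By Lemma 4.4 no root meets $\mathcal G$ on this interval. So the number of roots near each integer level is constant, and the winding numbers remain equal to $\sigma_{i,k}\ge p$. By Theorem 4.2, (c) holds at $q_1$ with $\varepsilon_0/2$. It then holds near $q_1$, by continuity for finitely many $k$ and by (9) for the others.

So $X$ is admissible at $q=q_0$, and it has as many roots near each integer level as a union of strings of content $N$.

### 6.4. The strings at $q_0$

By Theorem 4.2, Lemma 4.3 now applies with $\varepsilon=e^{-cp}$. Since $p\ge C\log L$, and $K$ and the $\sigma_a$ are $O(L)$, we can absorb their powers into $\varepsilon$ by decreasing $c$.

*Definition of the centres.* By (2),
$$T_k^{[r]}T_k^{[-r]}=T_{k+1}T_{k-1}(1+\psi_k).$$
The centres of type $(i,k)$ will be the zeros of $T_k^{[r]}$ with $|\operatorname{lev}|<1/2$. We have $T_k^{[r]}\approx H_k^{[r]}$, which is proportional to $Q_i^{[(1-k)r]}/Q_i^{[(k+1)r]}$. So there are $N_{i,k}$ centres, and they satisfy $|\operatorname{lev}|<\delta$.

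By (6) the centres are zeros of $1+\psi_k$. On the unit circle, $|\psi_k|^2=\psi_k\psi_k^*=1+O(\varepsilon)$. By Corollary 4.5, the centres of one type are simple, at mutual distance at least $c/L$, and within $O(\varepsilon)$ of the unit circle.

*Proof of (2).* We use the following observation. Let $D$ be a rational function with $D(0)=1$ and equally many zeros and poles, all in $|\operatorname{lev}|<\delta$. Let $E$ be holomorphic and nonzero on $|\operatorname{lev}|\le3/4$, and suppose that $DE=1+O(\varepsilon)$ on the part of $\mathcal G$ in this annulus. Then $D=1+O(\varepsilon)$ for $|\operatorname{lev}|\geq\delta$.

To see this, note that $\log D$ has only positive Laurent modes on the inner boundary circle, and only nonpositive modes on the outer one. This bounds the nonpositive modes of $\log E$ on the inner circle and its positive modes on the outer circle. So $E=1+O(\varepsilon)$ for $|\operatorname{lev}|\le1/2$, and the maximum principle gives the claim.

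Fix $i$. For $m\in\mathbb Z$, let $D_m(z)$ be the product of the $1-zq^m/x$ over the $x\in X_i$ near level $m$, divided by the same product for $X_i^{\rm id}$. Apply the observation to $H_k^{[r]}/T_k^{[r]}$ and, using (6), to $H_{k-1}/T_{k-1}$. For $|\operatorname{lev}|\ge\delta$ we get
$$D_{(1-k)r}/D_{(k+1)r}=1+O(\varepsilon),\qquad D_{(1-k)r}/D_{(k-1)r}=1+O(\varepsilon).$$
By descending induction on $k$, starting from $K$,
$$D_m=1+O(e^{-cp})\quad\text{for }|\operatorname{lev}|\geq\delta.\tag{10}$$
Multiplying over $m$ gives (2).

*Proof of (1).* The function $\psi_k/a_k^{\rm id}$ is holomorphic for $|\operatorname{lev}|\le1/2$. By (2) it equals $1+O(e^{-cp})$ on the boundary, hence everywhere in this annulus. Since $\psi_k(z_s)=-1$, we get (1).

We now move the centres radially onto the unit circle. This preserves (1), (2) and (10).

*Proof of (3).* Lift the annulus $|\operatorname{lev}|\le\delta$ to a strip $|\operatorname{Im}u|\le\delta$. Let $\mathcal B=\prod\tanh\frac{\pi(u-u_s)}{4\delta}$, where $u_s$ runs over the lifts of the centres that occur in the denominator of $D_m$. Then $|\mathcal B|=1$ on the boundary. By (10) and the maximum principle, $|(D_m-1)\mathcal B|\le e^{-cp}$ in the strip.

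The $u_s$ form at most $K$ families, each with spacing at least $c/L$. So at distance at least $\eta$ from all of them,
$$|\mathcal B|\ge\bigl(\eta\,e^{-C(1+L\delta)}\bigr)^K.$$
Take $\eta=e^{-cp/(2K)}$. Recall that $\delta=C_1/p$ and $p=O(L)$. If $p^2\ge CKL\log L$, then $|D_m-1|<1$ outside the discs of radius $\eta$ around the $u_s$, and $K\eta$ is much smaller than $1/L$.

Each connected component of the union of these discs therefore contains at most $K$ centres. By the argument principle, it contains as many roots of the numerator of $D_m$ as of its denominator. This proves (3).

### 6.5. End of the proof

The twists considered so far are dense in the compact torus, and the constants in (1)–(3) do not depend on $\zeta$. For an arbitrary $\zeta$ we take a limit of orthonormal eigenvectors, roots and centres. The centres of one type remain $c/L$ apart.

Finally, the eigenvalue determines $X$ by Lemma 2.4, and the numbers of roots near the integer levels determine $N$. So different contents have different eigenvalues, and hence orthogonal eigenvectors. ∎

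## 7. Proof of Theorem 3.2

In this section constants may depend on $\bar\lambda$. We write $\lambda=\lambda_L$.

### 7.1. Preliminary results

Let $h$ be real, regular and dominant. Let $\mathcal Q_{i,k}$ be the character of $W_k^{(i)}$ divided by $e^{k\Lambda_i}$, evaluated at $e^h$.

The classical limit of $W_k^{(i)}$ is a highest weight module over a truncated current algebra which does not depend on $k$ [3]. So $\mathcal Q_{i,k}$ is bounded coefficientwise by a fixed power of $\prod_{\alpha>0}(1-e^{-\alpha})^{-1}$. By [10, Theorem 3.3] it converges as $k\to\infty$, locally uniformly for $|e^{-\alpha_j}|<1$.

Interpolate $\log\mathcal Q_{j,l}$ linearly in $l$, and put $\pi_{i,k}=1-\mathcal Q_{i,k+1}\mathcal Q_{i,k-1}/\mathcal Q_{i,k}^2$. Telescoping gives $\prod_l(1-\pi_{j,l})^{\min(l,y)}=\mathcal Q_{j,y}^{-1}$. So the $Q$-system takes the form
$$\pi_a=e^{-k\alpha_i}\prod_j\mathcal Q_{j,\,kr_i/r_j}^{-C_{ij}}=e^{-k\alpha_i}\prod_b(1-\pi_b)^{\Gamma_{ab}}.\tag{11}$$
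In particular $0<\pi_{i,k}\le Ce^{-ck}$. For a content of weight $\lambda$ with all $P_a\ge0$, it follows that
$$M(N)\,\frac{e^{\lambda(h)}}{\chi_V(e^h)^L}=\prod_a\binom{\sigma_a}{N_a}\pi_a^{N_a}(1-\pi_a)^{P_a}.\tag{12}$$
The product is over all types, and each factor is a binomial probability.

**Lemma 7.1.** *We have*
$$\prod_a(1-\pi_a)\cdot\det\Bigl(\delta_{ab}+\Gamma_{ab}\frac{\pi_b}{1-\pi_b}\Bigr)=\prod_{\alpha>0}(1-e^{-\alpha(h)})^{-1}.$$

*Proof.* Apply Lagrange inversion to (11), as in [19]. As a power series in the $e^{-\alpha_i}$, the inverse of the left side is the unrestricted fermionic sum for $L=0$. By [10, Theorem 3.2] this sum is $\prod_{\alpha>0}(1-e^{-\alpha})$. Both sides are analytic on the open dominant chamber, because $\pi_{i,k}$ decays exponentially in a complex neighbourhood of each of its points. ∎

### 7.2. End of the proof

Choose $h_L$ so that the weights $\mu$ of $V$, weighted by $e^{\mu(h_L)}$, have mean $\lambda/L$. Then $h_L$ tends to a regular dominant $h$. Let $c_\lambda$ be the multiplicity in $W$ of the simple $U_q(\mathfrak g)$-module of highest weight $\lambda$. The local limit theorem and the Weyl character formula give (see [23])
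$$\frac{c_\lambda}{\dim W_\lambda}\longrightarrow\prod_{\alpha>0}(1-e^{-\alpha(h)}),\qquad c_\lambda\,\frac{e^{\lambda(h_L)}}{\chi_V(e^{h_L})^L}\ge L^{-C}.\tag{13}$$

By [4], $c_\lambda=\sum M(N)$, where $N$ runs over the contents of weight $\lambda$ with all $P_a\ge0$. These contents are $I$-tuples of partitions of size $O(L)$, so there are at most $e^{C\sqrt L}$ of them.

Call $N$ *typical* if the product (12), taken at $h_L$, is at least $e^{-C_2\sqrt L}$, where $C_2$ is a large constant. By (13), the typical contents contribute $(1-o(1))c_\lambda$ to the sum.

Let $N$ be typical. We have $\sigma_a\le CL$, so Hoeffding's inequality gives $N_a=\pi_a\sigma_a+O(L^{3/4})$. The factor of type $a$ in (12) is also at most $(e\sigma_a\pi_a/N_a)^{N_a}$. So for large $k$, either $N_{i,k}\le Le^{-ck}$ or this factor is at most $e^{-ckN_{i,k}}$. Hence
$$K\le C\sqrt L,\qquad\sum_{k\geq k_1}kN_{i,k}\le CLe^{-ck_1}+C\sqrt L\quad\text{for all }k_1.\tag{14}$$

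We claim that $\min_aP_a\geq cL$ for large $L$. Take a sequence of typical contents along which $N_a/L\to n_a$ for all $a$. By (14), $p_i/L$ converges uniformly to a function $\rho_i\geq0$. We have
$$n_{i,k}=\frac{\pi_{i,k}}{1-\pi_{i,k}}\,\frac{\rho_i(kr_i)}{r_i},\qquad\rho_i(\infty)=(\bar\lambda,\alpha_i)>0.$$
Suppose that $\rho_i(kr_i)=0$. Then $n_{i,k}=0$, so $\rho_i$ is concave on $[(k-1)r_i,(k+1)r_i]$ and vanishes on this interval. Repeating the argument gives $\rho_i(\infty)=0$, a contradiction. This proves the claim. It also shows that $N_{i,1}\geq1$ for large $L$.

So all of Theorem 3.1 applies to typical contents, with $p\geq cL$ and $K\le C\sqrt L$. The bound in (3) is then $e^{-c'\sqrt L}$.

It remains to count. We have
$$\frac{R(N)}{M(N)}=\prod_a\frac{P_a}{\sigma_a}\cdot\det\Bigl(\delta_{ab}+\sqrt{N_a/P_a}\;\Gamma_{ab}\sqrt{N_b/P_b}\Bigr).$$
For typical $N$, the ratio $N_a/P_a$ tends to $\pi_a/(1-\pi_a)$ for each $a$. The matrix added to the identity is positive semidefinite, and by (14) the tails of its trace are uniformly small. So it converges in trace norm.

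By Lemma 7.1, $R(N)/M(N)$ tends to $\prod_{\alpha>0}(1-e^{-\alpha(h)})^{-1}$, uniformly over typical contents. Together with (13) this gives
$$\sum_{N\text{ typical}}R(N)=(1-o(1))\dim W_\lambda.\qquad∎$$
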